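\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{ques}[lemm]{Question}

\begin{document}
\title{The Matsusaka--Ran theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the degree of an arbitrary subvariety of a polarized complex abelian variety, and we classify the cases of equality. For curves this is the theorem of Matsusaka and Ran. It follows that the least degree of a $d$-dimensional subvariety of a simple polarized abelian variety of dimension $g$ lies between $(g/e)^d$ and $g^d$. We also give a bound whose dependence on both $g$ and the degree of the polarization is optimal for fixed $d$.
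\end{abstract}
\maketitle

\section{Introduction}
Let $(A,L)$ be a polarized complex abelian variety of dimension $g$, and write $\chi(L)=(L^g)/g!$. By a classical theorem of Matsusaka and Ran (see \cite{Ma}, \cite{R} and \cite[Section 4]{D1}), an irreducible curve $C$ which generates $A$ satisfies $(L\cdot C)\geq g$. Equality holds exactly when $(A,L)$ is the Jacobian of $C$ and $C$ is an Abel--Jacobi curve. We consider the same problem in higher dimensions. All subvarieties are closed and irreducible.

\begin{ques}\label{Q}
How small can the degree $(L^d\cdot Z)$ of a $d$-dimensional subvariety $Z\subset A$ be, and which subvarieties are extremal? In particular, how does the least degree grow with $g$ when $A$ is simple?
\end{ques}

We first introduce the invariant in which the answer is expressed.

\subsection{Balanced subvarieties}
It is not enough to know that $Z$ generates $A$. For instance, the product of an Abel--Jacobi curve with $d-1$ elliptic curves has degree only $d!(g-d+1)$. One has to take into account how $Z$ meets all the abelian subvarieties.

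Let $Z\subset A$ be a subvariety of dimension $d\geq 1$. For an abelian subvariety $B$, we denote by $f_Z(B)$ the dimension of a general fiber of the map from $Z$ onto its image in $A/B$. We set
$$\nu(Z):=\max\Big\{\frac{f_Z(B)}{\dim B}\;\Big|\; B\neq 0 \text{ is an abelian subvariety of } A\Big\}.$$
Then $\frac dg\leq \nu(Z)\leq 1$. If $Z$ is a curve, $1/\nu(Z)$ is the dimension of the abelian subvariety generated by $Z-Z$.

We say that $Z$ is \emph{balanced} if $\nu(Z)=\frac dg$, and \emph{strictly balanced} if the maximum is attained only for $B=A$. Recall that $Z$ is \emph{geometrically nondegenerate} if $f_Z(B)=\max\{0,d+\dim B-g\}$ for all $B$. Such subvarieties are balanced. In particular, every subvariety of a simple abelian variety is balanced.

\subsection{Known results}
For a curve $C$ generating $A$, Debarre refined the Matsusaka--Ran inequality to $(L\cdot C)\geq g\,\chi(L)^{1/g}$ in \cite[Proposition 4.1]{D1}. One can apply this after cutting $Z$ down to a curve, but the bound so obtained is only linear in $g$. When $A$ is simple, Nakamaye's estimate of Seshadri constants \cite{Na} gives $(L^d\cdot Z)\geq e^{-d}\chi(L)^{d/g}$, with a coefficient which does not grow with $g$.

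Let $r(Z)$ be the rank of the restriction map
$$H^0(A,\Omega^d_A)\longrightarrow H^0(Z_{\mathrm{reg}},\Omega^d_{Z_{\mathrm{reg}}}).$$
Ran called $Z$ \emph{nondegenerate} if this map is injective. He proved that two nondegenerate subvarieties of dimensions $d$ and $g-d$ have intersection number at least $\binom gd$ (see \cite{R} and \cite[Theorem 3.1]{D2}). On a Jacobian, this shows that the Brill--Noether locus $W_d$ has the least degree among nondegenerate subvarieties. A related question for the supports of extremal generic vanishing sheaves was recently asked in \cite[Section 6]{Ch}.

Nondegeneracy is a real restriction: it fails for the Lagrangian surfaces in abelian fourfolds of \cite{BT} and \cite{S}. For a geometrically nondegenerate subvariety, the kernel of the restriction map contains no nonzero decomposable form \cite{R}. By a dimension count this gives $r(Z)\geq d(g-d)+1$, which is again linear in $g$. As far as we know, no bound superlinear in $g$ was available for the degrees of all subvarieties of simple abelian varieties, even for surfaces.

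\subsection{Main results}
Our first two theorems answer Question \ref{Q}, with no assumption on $Z$.

\begin{theo}\label{thm1}
Let $(A,L)$ be a polarized abelian variety and let $Z\subset A$ be a subvariety of dimension $d\geq 1$. Then
$$(L^d\cdot Z)\geq \frac{d!}{\nu(Z)^d}.$$
In particular, $(L^d\cdot Z)\geq d!\,(g/d)^d$ if $Z$ is balanced.
\end{theo}

\begin{theo}\label{thm2}
Equality holds in Theorem \ref{thm1} if and only if, after a translation, $Z$ is contained in an abelian subvariety $B$ and one of the following holds.
\begin{itemize}
\item[(1)] $Z=B$ and $L|_B$ is a principal polarization.
\item[(2)] $(B,L|_B)\simeq\prod_{i=1}^d(JC_i,\Theta_i)$, where $C_1,\ldots,C_d$ are smooth curves of the same genus $m\geq 2$, and $Z$ is the product of the Abel--Jacobi curves $C_i\subset JC_i$.
\end{itemize}
\end{theo}

A very general Jacobian is simple, and its subvariety $W_d$ has degree $g!/(g-d)!$. We therefore get the following.

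\begin{coro}\label{cor}
Let $\delta(g,d)$ be the least degree of a $d$-dimensional subvariety of a simple polarized abelian variety of dimension $g$. For all $1\leq d\leq g$,
$$\Big(\frac ge\Big)^d<d!\Big(\frac gd\Big)^d\leq \delta(g,d)\leq \frac{g!}{(g-d)!}\leq g^d.$$
\end{coro}

For non-principal polarizations we also prove an analogue of Debarre's refinement.

\begin{theo}\label{thm3}
Let $(A,L)$ be a polarized abelian variety of dimension $g$ and let $Z\subset A$ be a balanced subvariety of dimension $d\geq 1$. Then
$$(L^d\cdot Z)\geq \binom{2d}{d}^{-1/2}\Big(\frac gd\Big)^d\chi(L)^{d/g}\geq \Big(\frac{g}{2d}\Big)^d\chi(L)^{d/g}.$$
\end{theo}

\begin{rema}
The products in Theorem \ref{thm2} (2), polarized by $L=\sum a_i\Theta_i$, have degree $d!(g/d)^d\chi(L)^{d/g}$. So Theorem \ref{thm3} is optimal up to a factor depending only on $d$. We do not determine the best such factor, nor the exact value of $\delta(g,d)$. The proof of Theorem \ref{thm3} uses the recent solution of Bost's conjecture on tensor products of Euclidean lattices by Chen and Yuan \cite{CY}. Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor} do not depend on it.
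\end{rema}

The number $(L^d\cdot Z)/d!$ is the trace of an operator of rank $r(Z)$ whose nonzero eigenvalues are totally positive algebraic integers. Hence it is at least $r(Z)$. The comparison of a trace with a rank comes from \cite{R}, and for curves the use of integrality is that of \cite{D1}. To estimate $r(Z)$, we choose a flat metric on $A$ for which the tangent spaces of $Z$ are evenly distributed. The Khovanskii--Teissier inequalities then force the Pl\"ucker vectors of these tangent spaces to be nearly orthogonal on average. The choice of the metric follows Kempf--Ness \cite{KN} and Gurvits' operator scaling \cite{Gu}. Lemma \ref{overlap} is a Hermitian analogue of the entropic independence of log-concave polynomials \cite{AJKPV}.

\section{Preliminaries}
Throughout, $W$ is the tangent space of $A$ at the origin and $V=W^*=H^0(A,\Omega_A^1)$. By translation, we regard the tangent spaces of subvarieties as subspaces of $W$. We fix a subvariety $Z$ of dimension $d\geq 1$ and a projective resolution $\widetilde Z\to Z$. We put $r(Y)=1$ when $Y$ is a point.

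\subsection{Tangent spaces}
We use the following form of Ax's theorem (see \cite[Theorem 1]{Ax} and \cite[Section 5]{HP}).

\begin{theo}\label{Ax}
Let $K$ be a connected locally closed complex submanifold of an affine subspace of $W$ of dimension $u$. Let $F$ be the Zariski closure of the image of $K$ in $A$, and let $B$ be the smallest abelian subvariety a translate of which contains $F$. Then
$$\dim B-\dim F\leq u-\dim K.$$
\end{theo}

It allows us to pass from abelian subvarieties to arbitrary linear subspaces.

\begin{lemm}\label{linear}
Assume that $Z$ is balanced and let $U\subset W$ be a linear subspace. Then, for $z\in Z$ general,
$$\dim(T_zZ\cap U)\leq \frac dg\dim U.$$
The inequality is strict if $Z$ is strictly balanced, $d<g$ and $0\neq U\neq W$.
\end{lemm}

\begin{proof}
Let $k$ be the generic value of the left-hand side. There are countably many abelian subvarieties. So we can choose $z\in Z_{\mathrm{reg}}$ at which the value $k$ is attained and such that, for every abelian subvariety $B$, the fiber of $Z\to A/B$ has dimension $f_Z(B)$ at $z$.

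Lift a small neighborhood of $z$ in $Z$ to $W$. Its projection to $W/U$ has constant rank, so the fiber $K$ through the lift of $z$ is a manifold of dimension $k$, which we may assume connected. Let $F$ and $B$ be as in Theorem \ref{Ax}. Then $\dim F\leq f_Z(B)\leq\frac dg\dim B$. Moreover $K$ lies in a translate of $U\cap T_0B$, whose dimension we call $u$. Since $u\leq \dim B$, Theorem \ref{Ax} gives
$$k\leq u-\dim B+\dim F\leq u-\Big(1-\frac dg\Big)\dim B\leq \frac dg\,u\leq \frac dg\dim U.$$
If $d<g$ and equality holds throughout, then $U=T_0B$ and $f_Z(B)=\frac dg\dim B$. This proves the last assertion.
\end{proof}

\subsection{Hermitian metrics}
Let $h=\langle\cdot,\cdot\rangle$ be a Hermitian metric on $W$, linear in the first variable, and let $z_1,\ldots,z_g$ be unitary coordinates. To an endomorphism $b=(b_{kj})$ of $W$ we attach the translation invariant form
$$\omega_b=\frac i2\sum_{j,k} b_{kj}\,dz_j\wedge d\bar z_k.$$
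It is semipositive when $b$ is positive semidefinite. We write $\omega=\omega_{\mathrm{id}}$, and we denote by $[b]\in H^{1,1}(\widetilde Z,\mathbb C)$ the class of the pull-back of $\omega_b$. Let $\vol_h(Z)=\int_Z\omega^d/d!$ and let $\mu$ be the probability measure on $Z_{\mathrm{reg}}$ proportional to $\omega^d$.

For a subspace $P\subset W$, let $\Pi_P$ be the orthogonal projection onto $P$. If $\dim P=d$, let $t_P\in\bigwedge^dW$ be a unit vector spanning $\bigwedge^dP$. For $P=T_zZ$ we simply write $\Pi_z$ and $t_z$. We define positive semidefinite operators $\gamma$ on $W$ and $\rho$ on $\bigwedge^dW$ by
$$\gamma=\int\Pi_z\,d\mu(z),\qquad \rho(x)=\int\langle x,t_z\rangle\, t_z\,d\mu(z).$$
They depend on $h$, and $\tr\gamma=d$, $\tr\rho=1$. The image of $\rho$ is the span of the vectors $t_z$, so $\rk\rho=r(Z)$. We write $\|\gamma\|$ for the operator norm.

We recall the Khovanskii--Teissier inequality for K\"ahler classes and its equality case (see \cite[Section 5]{Dem} and \cite{FX}).

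\begin{theo}\label{KT}
Let $\alpha,\beta$ be nef real $(1,1)$-classes on a compact K\"ahler manifold of dimension $d$. Then $(\alpha^d)(\beta^d)^{d-1}\leq(\alpha\cdot\beta^{d-1})^d$. If $(\alpha^d)>0$, $(\beta^d)>0$ and $d\geq 2$, equality implies that $\alpha$ and $\beta$ are proportional.
\end{theo}

\begin{lemm}\label{overlap}
For every $d$-dimensional subspace $P\subset W$,
\begin{equation}\label{eq-overlap}
\langle\rho\, t_P,t_P\rangle\leq\Big(\frac{\tr(\gamma\Pi_P)}{d}\Big)^d.
\end{equation}
In particular, $\tr(\rho^2)\leq\|\gamma\|^d$.
\end{lemm}

\begin{proof}
Let $\alpha=\omega_{\Pi_P}$. On $T_zZ$ we have
$$\alpha^d=|\langle t_z,t_P\rangle|^2\,\omega^d,\qquad \alpha\wedge\omega^{d-1}=\frac1d\tr(\Pi_z\Pi_P)\,\omega^d.$$
After integration, \eqref{eq-overlap} is Theorem \ref{KT} for the classes $[\Pi_P]$ and $[\mathrm{id}]$. Its right-hand side is at most $\|\gamma\|^d$, and $\tr(\rho^2)=\int\langle\rho\, t_z,t_z\rangle\,d\mu(z)$.
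\end{proof}

\begin{lemm}\label{scaling}
Assume that $Z$ is balanced. Let $h_0$ be a Hermitian metric on $W$ and let $\eta>0$. There exists a metric $h$ with the same determinant as $h_0$ such that
$$\vol_h(Z)\leq\vol_{h_0}(Z)\quad\text{and}\quad \Big\|\gamma-\frac dg\,\mathrm{id}\Big\|\leq\eta.$$
If $Z$ is strictly balanced and $d<g$, there exists a metric for which $\gamma=\frac dg\,\mathrm{id}$.
\end{lemm}

\begin{proof}
Let $r=r(Z)$. Working with the metric $h_0$, write $\vol_{h_0}(Z)\rho=\sum_{k=1}^r\langle\cdot,v_k\rangle v_k$, and let $v=(v_1,\ldots,v_r)\in(\bigwedge^dW)^{\oplus r}$. For $a\in\SL(W)$ and $h=h_0(a\,\cdot,a\,\cdot)$, we have $\vol_h(Z)=|av|_{h_0}^2$.

Consider a nontrivial one-parameter subgroup of $\SL(W)$. It is diagonal in some coordinates $y_1,\ldots,y_g$, with weights $a_1\leq\cdots\leq a_g$ of sum zero. For $|I|=d$, the component of $v$ of index $I$ is nonzero if and only if $dy_I|_Z\neq0$, and it has weight $\sum_{j\in I}a_j$. Let $r_j$ be the rank of $dy_1,\ldots,dy_j$ on a general tangent space of $Z$, with $r_0=0$. By Lemma \ref{linear}, $r_j\geq\frac dgj$. The set $I=\{j\mid r_j>r_{j-1}\}$ satisfies $dy_I|_Z\neq0$, and its weight is
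$$da_g-\sum_{j<g}(a_{j+1}-a_j)r_j\leq da_g-\frac dg\sum_{j<g}(a_{j+1}-a_j)j=\frac dg\sum_ja_j=0.$$
By the Hilbert--Mumford criterion \cite[Chapter 2]{MFK}, the closure of the orbit of $v$ does not contain $0$.

Hence $h\mapsto\log\vol_h(Z)$ is bounded below on the symmetric space of metrics with the same determinant as $h_0$. If $b$ is traceless and $h$-Hermitian, its derivative at $s=0$ along $h(e^{sb}\cdot,\cdot)$ is $\tr(\gamma b)$. So its gradient is $\gamma-\frac dg\,\mathrm{id}$. The symmetric space is complete, so the gradient takes arbitrarily small values along the downward gradient flow starting at $h_0$.

If $Z$ is strictly balanced and $d<g$, the weight computed above is negative. Then the orbit of $v$ is closed and the function attains its minimum.
\end{proof}

\begin{coro}\label{rank}
If $Z$ is balanced, then $r(Z)\geq(g/d)^d$.
\end{coro}

\begin{proof}
For every metric, $1=(\tr\rho)^2\leq r(Z)\tr(\rho^2)\leq r(Z)\|\gamma\|^d$. We conclude by Lemma \ref{scaling}.
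\end{proof}

\subsection{Quotients by abelian subvarieties}

\begin{lemm}\label{fibration}
Let $B\neq0$ be an abelian subvariety with $f_Z(B)=\nu(Z)\dim B$. Let $\pi:A\to A/B$ be the quotient map and $Z'=\pi(Z)$. Translate $Z$ so that the origin is a very general point of it, and let $F$ be the component of $Z\cap B$ through the origin.
\begin{itemize}
\item[(1)] $F$ is balanced in $B$ and $\nu(F)=\nu(Z)$.
\item[(2)] If $\dim Z'>0$, then $\nu(Z')\leq\nu(Z)$. The inequality is strict if $B$ is maximal among the abelian subvarieties computing $\nu(Z)$.
\item[(3)] $r(Z)\geq r(F)\,r(Z')$.
\end{itemize}
\end{lemm}

\begin{proof}
We have $\dim F=f_Z(B)$. Since the origin is very general, $f_F(B_1)\leq f_Z(B_1)$ for all abelian subvarieties $B_1\subset B$. This gives (1). Assertion (2) follows from the equality $f_{Z'}(B_2/B)=f_Z(B_2)-f_Z(B)$ for $B_2\supset B$.

For (3), choose $r(Z')$ invariant forms $\alpha_i$ on $A/B$ of degree $\dim Z'$ which are independent on $Z'$. Choose also $r(F)$ invariant forms $\beta_j$ on $A$ of degree $\dim F$ which are independent on $F$. The independence of the $\beta_j$ can be tested at finitely many points of $F$ where $Z\to Z'$ is a submersion of manifolds. So it persists on all nearby fibers. A relation $\sum c_{ij}\,\pi^*\alpha_i\wedge\beta_j=0$ on $Z$ therefore gives $\sum_ic_{ij}\alpha_i=0$ on an open subset of $Z'$ for each $j$. Hence all $c_{ij}$ vanish.
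\end{proof}

We will also need the following consequence of Poincar\'e's reducibility theorem \cite[Section 5.3]{BL}. It is contained in \cite[Lemma 2.15]{J} and its proof, where it is attributed to Ito.

\begin{lemm}\label{splitting}
Let $L$ be an ample $\mathbb Q$-class on $A$, let $B$ be an abelian subvariety and let $B'$ be its complement with respect to $L$. Let $\pi:A\to A/B$ and $\pi':A\to A/B'$ be the quotient maps. There are ample $\mathbb Q$-classes $H$ on $A/B$ and $H'$ on $A/B'$ such that $L=\pi^*H+\pi'^*H'$. Moreover $\chi(L)=\chi(L|_B)\chi(H)$.
\end{lemm}

\section{The lower bound}

\begin{prop}\label{trace}
For every polarization $L$ on $A$, we have $(L^d\cdot Z)\geq d!\,r(Z)$.
\end{prop}

\begin{proof}
Let $h$ be the metric for which $\omega$ represents $c_1(L)$. With $c_d=i^{d^2}/2^d$ and $|I|=|J|=d$, set
$$G_{IJ}=c_d\int_Zdz_I\wedge d\bar z_J.$$
The matrix $G$ is positive semidefinite of rank $r(Z)$, and $\tr G=(L^d\cdot Z)/d!$.

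Let $p_1,p_2:A\times A\to A$ be the projections and consider the divisor class $\lambda=(p_1+p_2)^*L-p_1^*L-p_2^*L$. The cycle
$$\Gamma=\frac{(-1)^d}{d!}\,p_1^*Z\cdot\lambda^d$$
has codimension $g$ in $A\times A$. Since $H^*(A\times A,\mathbb Z)$ is an exterior algebra, the class $\lambda^d/d!$ is integral. So the correspondence $\Gamma$ preserves $H^d(A,\mathbb Z)$, and its eigenvalues are algebraic integers.

In the coordinates $(z,w)$ on $A\times A$, the class $\lambda$ is represented by $\frac i2\sum(dz_j\wedge d\bar w_j+dw_j\wedge d\bar z_j)$. On $Z\times A$, the product of $dz_I$ with any $dz_j$ vanishes. Hence, on $Z\times A$,
$$dz_I\wedge\frac{\lambda^d}{d!}=c_d\sum_Jdz_I\wedge dw_J\wedge d\bar z_J,$$
and $\Gamma_*(dz_I)=\sum_JG_{IJ}\,dz_J$. Thus the eigenvalues of $\Gamma_*$ on $H^0(A,\Omega^d_A)$ are those of $G$. Let $\xi_1,\ldots,\xi_{r(Z)}$ be the nonzero ones. They are positive algebraic integers.

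The action of an algebraic correspondence on regular differential forms is defined algebraically, so it is compatible with automorphisms $\sigma$ of the field $\mathbb C$. Therefore $\sigma(\xi_k)$ is a nonzero eigenvalue of the operator attached to the conjugate triple $(A^\sigma,L^\sigma,Z^\sigma)$. By what we have just shown, it is positive. So $\xi_k$ is totally positive.

The norm of $\xi_k$ is a positive integer, so the arithmetic mean of its conjugates is at least $1$. Now apply the normalized trace $\overline{\mathbb Q}\to\mathbb Q$ to the equality $\sum_k\xi_k=(L^d\cdot Z)/d!$. We get $(L^d\cdot Z)/d!\geq r(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{trace}, it suffices to prove
\begin{equation}\label{eq-rank}
r(Z)\geq\nu(Z)^{-d}.
\end{equation}
We argue by induction on $d$. Let $B$ be maximal among the abelian subvarieties computing $\nu(Z)$, and use the notation of Lemma \ref{fibration}. By Corollary \ref{rank}, $r(F)\geq\nu(Z)^{-\dim F}$. If $Z'$ is a point, then $Z=F$ and we are done. Otherwise, by induction,
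$$r(Z')\geq\nu(Z')^{-\dim Z'}>\nu(Z)^{-\dim Z'},$$
and Lemma \ref{fibration} (3) gives \eqref{eq-rank} with strict inequality.
\end{proof}

\section{Subvarieties of minimal degree}

\subsection{The strictly balanced case}
We will repeatedly use the following fact, to which we refer as \emph{separating the variables}. Let $D$ be a ball in a complex vector space. If a function on $D\times D$ is holomorphic in one variable, antiholomorphic in the other, and vanishes on a nonempty open subset of the diagonal, then it vanishes identically.

\begin{prop}\label{stable}
Assume that $Z$ is strictly balanced, that $d<g$ and that $r(Z)=(g/d)^d$. Then $d=1$.
\end{prop}

\begin{proof}
Suppose that $d\geq2$ and put $m=g/d$. By Lemma \ref{scaling}, we can choose the metric so that $\gamma=\frac1m\mathrm{id}$. Then $\rho$ has trace $1$ and rank $m^d$, and $\tr(\rho^2)\leq m^{-d}$. Hence $m^d\rho$ is the orthogonal projection onto the span $E$ of the vectors $t_z$. If $t_P\in E$, equality holds in \eqref{eq-overlap}. So Theorem \ref{KT} gives
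\begin{equation}\label{eq-constant}
[\Pi_P]=\frac1m[\mathrm{id}]\qquad\text{whenever } t_P\in E.
\end{equation}

Fix a smooth point of $Z$, with tangent space $T$. Near this point, $Z$ is the graph of a holomorphic map $\varphi:D\to T^\perp$, where $D\subset T$ is a ball centered at $0$. Let $M_u\in\Hom(T,T^\perp)$ be the differential of $\varphi$ at $u$. Then $M_0=0$, and we may assume that $\|M_u\|<1$ on $D$. We extend maps defined on $T$ or on $T^\perp$ by zero to endomorphisms of $W$. For $M,N\in\Hom(T,T^\perp)$, we write $1+M:T\to W$ for the parametrization of the graph of $M$, and we set
$$p(M,N)=(1+M)(1+N^*M)^{-1}(1+N)^*$$
whenever $1+N^*M$ is invertible on $T$. Note that $p(M,M)$ is the orthogonal projection onto the graph of $M$.

{\bf Step 1.} Fix $u\in D$ and write $M=M_u$. We show that $[p(\tau M,\tau M)]$ is independent of $\tau\in\mathbb C$.

By \eqref{eq-constant}, the function $(u,v)\mapsto[p(M_u,M_v)]$ is constant on the diagonal. Separating the variables, we see that it is constant. Since $p(M,0)=\Pi_T+M$, we get $[M]=0$, and by conjugation $[M^*]=0$. Hence the class of $b_\tau=(1+\tau M)(1+\tau M)^*$ depends only on $|\tau|$.

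Let $w_\tau=\bigwedge^d(1+\tau M)\,t_T$. As in the proof of Lemma \ref{overlap}, we have $\langle\rho w_\tau,w_\tau\rangle=[b_\tau]^d/[\mathrm{id}]^d$. Thus both $\langle\rho w_\tau,w_\tau\rangle$ and $|w_\tau|^2=\det(1+|\tau|^2M^*M)$ depend only on $|\tau|$. Since $w_1\in E$, it follows that $w_\tau\in E$ for $|\tau|=1$. As $w_\tau$ is polynomial in $\tau$, this holds for all $\tau$, and we conclude by \eqref{eq-constant}.

{\bf Step 2.} Let $T=\bigoplus_sT_s$ be the decomposition into eigenspaces of $M^*M$, and let $k_s=\dim T_s$. We show that $M^*M_v$ preserves each $T_s$, for all $v\in D$.

Average $[p(\tau M,\tau M)]$ over the circle $|\tau|^2=x$. By Step 1, the class
$$\sum_{s>0}\frac{[\Pi_{T_s}]+xs\,[\Pi_{MT_s}]}{1+xs}$$
is independent of $x>0$. Therefore $[\Pi_{T_s}]=[\Pi_{MT_s}]$ for each eigenvalue $s>0$.

The orthogonal projection $q$ onto $T_s\oplus MT_s$ thus has class $2[\Pi_{T_s}]$. If $k_s<d$, we get $\int_Z\omega_q^{k_s+1}\wedge\omega^{d-k_s-1}=0$, so the integrand vanishes. Hence $q$ has rank at most $k_s$ on every tangent space of $Z_{\mathrm{reg}}$. This is also true if $k_s=d$.

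Apply this to the graph of $M_v$, which projects onto $T_s$. We find that $M_vy$ is orthogonal to $MT_s$ whenever $y\in T$ is orthogonal to $T_s$. In other words, $M^*M_v$ preserves the orthogonal complement of $T_s$ in $T$. This also holds for $s=0$, since $M$ vanishes on that eigenspace. The claim follows.

In particular, $M_u^*M_u$ commutes with $M_u^*M_v$ for all $u,v$. Separating the variables, $M_u^*M_a$ commutes with $M_u^*M_v$ for all $a,u,v$. Taking adjoints and renaming the variables, we obtain that
\begin{equation}\label{eq-commute}
M_v^*M_v\ \text{ commutes with }\ M_u^*M_v\quad\text{for all } u,v\in D.
\end{equation}

{\bf Step 3.} Assume that $M_u^*M_u$ has at least two eigenvalues for some $u$, and keep the decomposition $T=\bigoplus T_s$ attached to this $u$.

For $v$ close to $u$, the operator $M_u^*M_v$ is block diagonal and its blocks have disjoint spectra. By \eqref{eq-commute}, $M_v^*M_v$ is block diagonal too. Separating the variables, $M_a^*M_v$ is block diagonal for all $a,v\in D$. So the subspaces
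$$U_s=T_s+\sum_{v\in D}M_v(T_s)$$
are pairwise orthogonal. The graph of every $M_v$ meets $U_s$ in dimension at least $k_s$. By Lemma \ref{linear}, $k_s<\frac dg\dim U_s$. Summing over $s$ gives $d<d$, a contradiction.

{\bf Step 4.} It remains to treat the case where $M_u^*M_u$ is a scalar for all $u$. Separating the variables, $M_u^*M_v$ is then a scalar for all $u,v$.

Fix $u$. The map $\psi=M_u^*\varphi:D\to T$ satisfies $\partial_j\psi_i=c\,\delta_{ij}$ for some function $c$. Given $j$, choose $i\neq j$, which is possible since $d\geq2$. Then $\partial_jc=\partial_i\partial_j\psi_i=0$. So $c$ is constant, and $c=0$ because $M_0=0$. Hence $M_u=0$ for all $u$. All tangent spaces of $Z$ are then equal to $T$, which contradicts Lemma \ref{linear} for $U=T$.
\end{proof}

\subsection{The proof of Theorem \ref{thm2}}
For the induction we need a statement which allows $\mathbb Q$-polarizations.

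\begin{prop}\label{extremal}
Assume that $Z$ is balanced, that $m=g/d>1$ and that $r(Z)=m^d$. Then, for every ample $\mathbb Q$-class $L$,
$$(L^d\cdot Z)\geq d!\,m^d\chi(L)^{1/m}.$$
If equality holds, then $A\simeq\prod_{i=1}^dJC_i$ for smooth curves $C_i$ of genus $m$, the subvariety $Z$ is a translate of $\prod C_i$, and $L=\sum a_i\Theta_i$ with $a_i\in\mathbb Q_{>0}$.
\end{prop}

\begin{proof}
Since $m^d$ is an integer, $m$ is an integer, and $m\geq2$. We use induction on $d$.

For $d=1$ we recall the argument of \cite[Proposition 4.1]{D1}. We may assume that $L$ is integral. The curve $Z$ generates $A$, so the induced map $j:J\widetilde Z\to A$ is surjective and $L'=\hat\jmath^{\,*}\Theta$ is a polarization on $\hat A$. The endomorphism $\varphi_{L'}\circ\varphi_L$ acts on $V$ with the same eigenvalues as the matrix $G$ of Proposition \ref{trace} (see \cite[Section 11.6]{BL}). These eigenvalues are positive, with sum $(L\cdot Z)$ and product $\chi(L)\chi(L')$. This gives the inequality. In case of equality, $\chi(L')=1$ and $\varphi_{L'}\circ\varphi_L$ is a scalar. Then $\hat A$ is a principally polarized factor of $J\widetilde Z$. As $\Theta$ is irreducible, $j$ is an isomorphism, and $L$ is proportional to $\Theta$.

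Let now $d\geq2$. By Proposition \ref{stable}, there exists an abelian subvariety $0\neq B\neq A$ with $f_Z(B)=\frac1m\dim B$. Call this number $k$, so that $0<k<d$. We use the notation of Lemmas \ref{fibration} and \ref{splitting}. The subvarieties $F\subset B$ and $Z'\subset A/B$ are balanced, of dimensions $k$ and $d-k$. By Corollary \ref{rank} and Lemma \ref{fibration} (3), $r(F)=m^k$ and $r(Z')=m^{d-k}$. So the induction hypothesis applies to both.

Let $\Phi=Z\cap B$, which is a general fiber of $Z\to Z'$. Expanding $(\pi'^*H'+\pi^*H)^d$ and keeping one term, we get
\begin{align*}
(L^d\cdot Z)&\geq\binom dk(L^k\cdot\Phi)(H^{d-k}\cdot Z')\geq\binom dk(L^k\cdot F)(H^{d-k}\cdot Z')\\
&\geq d!\,m^d\chi(L|_B)^{1/m}\chi(H)^{1/m}=d!\,m^d\chi(L)^{1/m}.
\end{align*}

Assume that equality holds. Then $\Phi=F$, and $(B,L|_B,F)$ and $(A/B,H,Z')$ are products as in the statement. Moreover the other terms of the expansion vanish, so $(\pi'^*H')^{k+1}\cdot L^{d-k-1}\cdot Z=0$. Hence $\dim\pi'(Z)=k$ and $\pi'(Z)=\pi'(F)$. This means that $Z\subset F+Y$, where $Y=B'\cap\pi^{-1}(Z')$.

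The variety $Z'$ is smooth and its fundamental group surjects onto that of $A/B$. So its \'etale cover $Y$ is irreducible, and $Z=F+Y$ for dimension reasons. Then $F=Z\cap B=F+(B\cap B')$. A product of Abel--Jacobi curves of genus at least $2$ is not preserved by any nonzero translation. Therefore $B\cap B'=0$, and $(A,L,Z)$ is the product of $(B,L|_B,F)$ and $(A/B,H,Z')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume that equality holds in Theorem \ref{thm1}. By Proposition \ref{trace}, equality holds in \eqref{eq-rank}. The proof of \eqref{eq-rank} shows that a translate of $Z$ is then a balanced subvariety of an abelian subvariety $B$, with $\dim B=md$ and $m=1/\nu(Z)$.

If $m=1$, then $Z=B$ and $\chi(L|_B)=1$. If $m>1$, we apply Proposition \ref{extremal} in $B$. It gives $\chi(L|_B)=1$, and we are in its equality case. The coefficients $a_i$ are positive integers with product $1$, so we are in case (2).

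Conversely, in case (1) we have $\nu(Z)=1$ and $(L^d\cdot Z)=d!$. In case (2) we have $(L^d\cdot Z)=d!\,m^d$ and $\nu(Z)\geq1/m$, so it remains to check that $\nu(Z)\leq1/m$. Let $U\subset W$ be a subspace and write $J_i=T_0JC_i$. Let $U_i$ be the projection of $U\cap(J_1\oplus\cdots\oplus J_i)$ to $J_i$. A general tangent line of $C_i$ is contained in $U_i$ only if $U_i=J_i$. Hence, for $z$ general,
$$\dim(T_zZ\cap U)\leq\#\{i\mid U_i=J_i\}\leq\frac1m\dim U.$$
We conclude by applying this to the tangent spaces of the abelian subvarieties of $A$.
\end{proof}

\section{Non-principal polarizations}

\subsection{Filtrations}
By a \emph{weighted filtration} on a finite-dimensional vector space $E$ we mean a flag $0=E_0\subset E_1\subset\cdots\subset E_l=E$ together with real weights $x_1>\cdots>x_l$. Its \emph{mean} is $\sum_jx_j\dim(E_j/E_{j-1})/\dim E$. We denote by $(E^{\otimes n})^{\geq x}$ the sum of the subspaces $E_{j_1}\otimes\cdots\otimes E_{j_n}$ with $x_{j_1}+\cdots+x_{j_n}\geq x$.

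Via the wedge product, we regard $G(\alpha,\beta)=c_d\int_Z\alpha\wedge\bar\beta$ as a Hermitian form on $V^{\otimes d}$. The following lemma strengthens Corollary \ref{rank}. The use of the law of large numbers for filtrations on tensor powers is borrowed from \cite{FW}.

\begin{lemm}\label{filtered}
Assume that $Z$ is balanced. Consider two weighted filtrations on $V$, with means $a$ and $a'$, and let $\epsilon>0$. Let $E_k=(V^{\otimes dk})^{\geq k(da-\epsilon)}$ for the first filtration and $E'_k=(V^{\otimes dk})^{\geq k(da'-\epsilon)}$ for the second. Let $R_k$ be the rank of $G^{\otimes k}$ on $E_k\times E_k'$. Then
$$\liminf_{k\to\infty}R_k^{1/k}\geq(g/d)^d.$$
\end{lemm}

\begin{proof}
Choose a metric with $\|\gamma-\frac dg\mathrm{id}\|\leq\eta$. Use it to identify $V$ antilinearly with $W$. Embed $\bigwedge^dW$ isometrically in $W^{\otimes d}$ as the antisymmetric tensors, and extend $\rho$ by zero. Then $G$ becomes, up to conjugation and a positive factor, the form defined by $\rho$. Put $\rho_k=\rho^{\otimes k}$, and let $P_k$ and $P'_k$ be the orthogonal projections onto $E_k$ and $E_k'$. We have $R_k=\rk(P_k\rho_kP'_k)$.

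Let $b$ be the Hermitian operator on $W$ which splits the first filtration orthogonally and has the weights as eigenvalues. Let $b^{(n)}$ be its action on $W^{\otimes n}$ as a derivation. Then $P_k$ is the spectral projection of $b^{(dk)}$ for the interval $[k(da-\epsilon),\infty)$. The spectral distribution of $b^{(dk)}$ with respect to $\rho_k$ is the $k$-th convolution power of that of $b^{(d)}$ with respect to $\rho$. The latter has mean
$$\tr(\rho\, b^{(d)})=\int\tr(\Pi_zb)\,d\mu(z)=\tr(\gamma b).$$
The eigenvalues of $b$ do not depend on the metric, and $\frac dg\tr b=da$. So this mean exceeds $da-\epsilon$ when $\eta$ is small. By the law of large numbers, $\tr(\rho_k(1-P_k))\to0$. In the same way, $\tr(\rho_k(1-P'_k))\to0$.

Write $1-P_k'P_k=(1-P_k')+P_k'(1-P_k)$. The Cauchy--Schwarz inequality gives
$$|1-\tr(P_k\rho_kP_k')|\leq\tr(\rho_k(1-P'_k))+\tr(\rho_k(1-P_k))^{1/2}\longrightarrow0.$$
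On the other hand, the square of the Hilbert--Schmidt norm of $P_k\rho_kP'_k$ is at most $\tr(\rho^2)^k$. By Lemma \ref{overlap},
$$|\tr(P_k\rho_kP_k')|^2\leq R_k\tr(\rho^2)^k\leq R_k\Big(\frac dg+\eta\Big)^{dk}.$$
We let $k\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Euclidean lattices}
The \emph{slope} of a Euclidean lattice $N\neq0$ is $-\log\covol(N)/\rk N$, and $N$ is \emph{semistable} if no nonzero sublattice has larger slope. Every lattice has a canonical filtration by primitive sublattices whose successive quotients, with the quotient metrics, are semistable of decreasing slopes (see for instance \cite{BC}). We take these slopes as weights. The mean of this weighted filtration is the slope of $N$. The next theorem, conjectured by Bost, is a special case of the main result of \cite{CY}.

\begin{theo}[Chen--Yuan]\label{bost}
The tensor product of two semistable Euclidean lattices is semistable.
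\end{theo}

The lattice $(N^{\otimes n})^{\geq x}$ has a filtration whose successive quotients are tensor products of $n$ graded pieces of the canonical filtration, with sum of slopes at least $x$. By Theorem \ref{bost} they are semistable of slope at least $x$. The property that all quotients have slope at least $x$ is stable under extensions. Hence
\begin{equation}\label{eq-quotient}
\covol(\overline S)\leq e^{-x\rk\overline S}\quad\text{for each torsion free quotient $\overline S$ of } (N^{\otimes n})^{\geq x}.
\end{equation}

\subsection{The proof of Theorem \ref{thm3}}
Let $h$ be any Hermitian metric on $W$ for which $A$ has volume $1$. Its real part makes $N=H^1(A,\mathbb Z)$ a Euclidean lattice of slope $0$. Let $\zeta\in H_{2d}(A,\mathbb R)=\bigwedge^{2d}_{\mathbb R}W$ be the class of $Z$. We estimate its Euclidean norm from both sides.

{\bf Step 1.} We show that $(2d)!\,|\zeta|^2\geq(g/d)^d$.

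The formula $Q(\alpha,\beta)=\int_Z\alpha\wedge\beta$ defines an integral bilinear form on $N^{\otimes d}$. The square of its Hilbert--Schmidt norm is $(2d)!\,|\zeta|^2$.

The canonical filtration of $N$ induces weighted filtrations on the subspace $V\subset N_{\mathbb C}$ and on the quotient $N_{\mathbb C}/V\simeq\overline V$. Their means are $a$ and $-a$ for some real number $a$. Fix $\epsilon>0$ and set
$$S=(N^{\otimes dk})^{\geq k(da-\epsilon)},\qquad S'=(N^{\otimes dk})^{\geq k(-da-\epsilon)}.$$
Let $R$ be the rank of $Q^{\otimes k}$ on $S\times S'$.

We apply Lemma \ref{filtered} to the filtration on $V$ and to the complex conjugate of the filtration on $\overline V$. Then $S_{\mathbb C}$ contains $E_k$, and $S'_{\mathbb C}$ maps onto the conjugate of $E_k'$ in $\overline V^{\otimes dk}$. For $\alpha\in V^{\otimes d}$, the number $Q(\alpha,\beta)$ depends only on the image of $\beta$ in $\overline V^{\otimes d}$. Therefore $R\geq R_k$, which is positive for $k$ large.

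Let $\overline S$ and $\overline{S'}$ be the quotients of $S$ and $S'$ by the left and right kernels of this pairing. Let $\sigma_1,\ldots,\sigma_R$ be its nonzero singular values. The determinant of the pairing in integral bases of $\overline S$ and $\overline{S'}$ is a nonzero integer. So, by \eqref{eq-quotient},
$$1\leq\covol(\overline S)\covol(\overline{S'})\prod_i\sigma_i\leq e^{2k\epsilon R}\prod_i\sigma_i.$$
By the inequality of arithmetic and geometric means,
$$\big((2d)!\,|\zeta|^2\big)^k\geq\sum_i\sigma_i^2\geq R\,e^{-4k\epsilon}\geq R_k\,e^{-4k\epsilon}.$$
We take $k$-th roots, apply Lemma \ref{filtered} and let $\epsilon\to0$.

{\bf Step 2.} We show that $|\zeta|^2\leq\vol_h(Z)^2\|\gamma\|^d$.

We have $\zeta=\vol_h(Z)\int\tau_z\,d\mu(z)$, where $\tau_z$ is the oriented unit $2d$-vector of $T_zZ$. The scalar product of $\tau_z$ and $\tau_{z'}$ is the real determinant of the orthogonal projection $T_zZ\to T_{z'}Z$, which equals $|\langle t_z,t_{z'}\rangle|^2$. Hence $|\zeta|^2=\vol_h(Z)^2\tr(\rho^2)$, and we apply Lemma \ref{overlap}.

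{\bf Step 3.} Let $h_0$ be the metric whose K\"ahler form represents $\chi(L)^{-1/g}c_1(L)$. It gives $A$ volume $1$. Choose $h$ as in Lemma \ref{scaling}. By Steps 1 and 2,
$$\frac{(L^d\cdot Z)}{d!\,\chi(L)^{d/g}}=\vol_{h_0}(Z)\geq\vol_h(Z)\geq\frac{1}{\sqrt{(2d)!}}\Big(\frac gd\Big)^{d/2}\Big(\frac dg+\eta\Big)^{-d/2}.$$
Letting $\eta\to0$, we get the first inequality of Theorem \ref{thm3}. The second follows from $\binom{2d}{d}\leq4^d$. \qed

\begin{thebibliography}{AJKPV}

\bibitem[AJKPV]{AJKPV} N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong, \emph{Entropic independence I: Modified log-Sobolev inequalities for fractionally log-concave distributions and high-temperature Ising models}, arXiv:2106.04105.

\bibitem[Ax]{Ax} J. Ax, \emph{Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972), 1195--1204.

\bibitem[BL]{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, second edition, Springer, 2004.

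\bibitem[BT]{BT} F. Bogomolov and Y. Tschinkel, \emph{Lagrangian subvarieties of abelian fourfolds}, Asian J. Math. \textbf{4} (2000), 19--36.

\bibitem[BC]{BC} J.-B. Bost and H. Chen, \emph{Concerning the semistability of tensor products in Arakelov geometry}, J. Math. Pures Appl. \textbf{99} (2013), 436--488.

\bibitem[CY]{CY} H. Chen and Y. Yuan, \emph{On the tensor product of semistable Hermitian adelic vector bundles over an adelic curve}, arXiv:2611.28474.

\bibitem[Ch]{Ch} Y. Chen, \emph{Extremal generic vanishing sheaves}, arXiv:2612.44105.

\bibitem[D1]{D1} O. Debarre, \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France \textbf{122} (1994), 343--361.

\bibitem[D2]{D2} O. Debarre, \emph{Minimal cohomology classes and Jacobians}, J. Algebraic Geom. \textbf{4} (1995), 321--335.

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. \textbf{37} (1993), 323--374.

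\bibitem[FW]{FW} G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem[FX]{FX} J. Fu and J. Xiao, \emph{Teissier's problem on proportionality of nef and big classes over a compact K\"ahler manifold}, Algebr. Geom. \textbf{6} (2019), 177--185.

\bibitem[Gu]{Gu} L. Gurvits, \emph{Classical complexity and quantum entanglement}, J. Comput. System Sci. \textbf{69} (2004), 448--484.

\bibitem[HP]{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 813--858.

\bibitem[J]{J} Z. Jiang, \emph{Angehrn-Siu-Helmke's method applied to abelian varieties}, Forum Math. Sigma \textbf{11} (2023). The numbering refers to the arXiv version.

\bibitem[KN]{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.

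\bibitem[Ma]{Ma} T. Matsusaka, \emph{On a characterization of a Jacobian variety}, Mem. Coll. Sci. Univ. Kyoto Ser. A \textbf{32} (1959), 1--19.

\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem[Na]{Na} M. Nakamaye, \emph{Seshadri constants on abelian varieties}, Amer. J. Math. \textbf{118} (1996), 621--635.

\bibitem[R]{R} Z. Ran, \emph{On subvarieties of abelian varieties}, Invent. Math. \textbf{62} (1981), 459--479.

\bibitem[S]{S} C. Schoen, \emph{A family of surfaces constructed from genus 2 curves}, Internat. J. Math. \textbf{18} (2007), 585--612.

\end{thebibliography}
\end{document}
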